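# Kapustin–Witten Floer cohomology of three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed oriented Riemannian 3-manifold $Y$ we construct a $\mathbb Z$-graded Floer complex whose differential counts solutions of perturbed Kapustin–Witten equations on $\mathbb R\times Y$. We prove that its cohomology is the sheaf-theoretic $SL(2,\mathbb C)$ Floer cohomology of Abouzaid and Manolescu. We also disprove a conjecture of Muñoz-Echániz relating the Euler characteristic of this theory to Milnor numbers.

## 1. Introduction

Let $Y$ be a closed connected oriented 3-manifold, and let $X$ be the scheme of irreducible $SL(2,\mathbb C)$ characters of $\pi_1Y$. Using a Heegaard splitting, Abouzaid and Manolescu [AM] constructed a perverse sheaf $P$ on $X$ and defined
$$HP^*(Y)=\mathbb H^*(X;P),\qquad \lambda^P(Y)=\chi(HP^*(Y)).$$
They conjectured that an $SL(2,\mathbb C)$ Floer cohomology, if one can be defined by gauge theory, is isomorphic to $HP^*(Y)$. There are two obstacles. The scheme $X$ can be noncompact, singular and nonreduced. Also, sequences of solutions of the relevant equations can diverge [T2, T3].

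The best previous result I know is due to Muñoz-Echániz [ME]. For Seifert-fibered homology spheres with Seifert metrics, he recovers $\lambda^P$ and the Poincaré polynomial of $HP^*$ by counting certain critical points of a perturbed Chern–Simons functional. His proof uses the smoothness of $X$ and Hitchin's circle action, and it does not construct a differential. For related results on holomorphic Lagrangians see [SV, GS].

**Theorem A.** *Let $Y$ be any closed connected oriented 3-manifold, with any Riemannian metric. There are small perturbations of the imaginary part of the complex Chern–Simons functional with the following properties.*

1. *The critical points near a large compact part of $X$ are finite in number and have integer gradings.*
2. *Two such points at the same volume level, with gradings differing by one, are joined by finitely many solutions of the perturbed Kapustin–Witten equations, up to gauge and translation.*
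3. *Counting these solutions defines a cochain complex whose cohomology is $HP^*(Y)$.*

*In particular $\sum_x(-1)^{\operatorname{gr}x}=\lambda^P(Y)$.*

The precise statement is Theorem 2.1. The last formula is the $SL(2,\mathbb C)$ analogue of Taubes's theorem on the Casson invariant [T1]. No bound is imposed on the solutions in (2): their compactness is proved.

Two features of the construction should be noted. First, like $HP^*$, the complex is a direct sum over the finitely many volumes of flat connections. We neither count nor control solutions between different volumes. Second, over $\mathbb F_2$ the complex is defined purely by gauge theory. Over $\mathbb Z$ the signs use the orientation of $X$ chosen in [AM], and we do not give an independent description of them.

Muñoz-Echániz also conjectured that $\lambda^P=\mu/4$ for a homology sphere link of an isolated complete intersection surface singularity with Milnor number $\mu$. He proved this in the weighted-homogeneous case. It fails in general.

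**Theorem B.** *The link of $z^5+(y^2-x^3)^2-4x^5y-x^7=0$ is an integral homology sphere with $\mu=64$ and $\lambda^P=14$.*

The proof of Theorem A has three main steps. We build a single finite-dimensional function whose vanishing cycles give $P$ near a given compact part of $X$ (§3). We use the Łojasiewicz inequality to trap the perturbed trajectories (§6). We then compare the two flows by the Conley index (§7). The Galerkin method follows ideas of Conley–Zehnder, Manolescu and Lidman–Manolescu [LM]. The use of Łojasiewicz's inequality for such flows goes back to Simon and to Morgan–Mrowka–Ruberman. The idea of localising by a small multiple of a proper function is taken from [ME].

## 2. The Floer complex

### The equations

Give $\mathfrak{su}_2$ the inner product $-\operatorname{tr}(ab)$. The symbols $\langle\,,\rangle$, $\|\cdot\|$ and $\nabla$ refer to the real $L^2$ product. Let $B$ be its complex bilinear extension to forms with values in $\mathfrak{sl}_2=\mathfrak{su}_2\otimes\mathbb C$. A bar denotes the conjugation fixing $\mathfrak{su}_2$.

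A *configuration* is a triple $c=(A,\Phi,\psi)$ of Sobolev class $H^3$, where $A$ is an $SU(2)$ connection, $\Phi\in\Omega^1(\mathfrak{su}_2)$ and $\psi\in\Omega^0(\mathfrak{su}_2)$. Put $\mathbb A=A+i\Phi$. Let $\mathcal B$ be the Hilbert manifold of unitary gauge classes of configurations for which $(A,\Phi)$ has stabiliser $\pm1$. Normalise $dCS(\alpha)=B(\alpha,*F_{\mathbb A})$ and set
$$S(c)=\operatorname{Im}CS(\mathbb A)+\langle d_A^*\Phi,\psi\rangle,\qquad \nabla S=\big(i*\overline{F_{\mathbb A}}+i\,d_{\mathbb A}\psi,\ d_A^*\Phi\big).$$
The function $S$ is gauge invariant. With $\phi=\Phi-\psi\,dt$, the equation $\dot c=-\nabla S$ is the Kapustin–Witten system
$$F_{\mathbf A}-\phi\wedge\phi+\star d_{\mathbf A}\phi=0,\qquad d_{\mathbf A}^*\phi=0$$
on $\mathbb R\times Y$ in temporal gauge [W]. The Bianchi identity gives
$$\|\nabla S\|^2=\|F_{\mathbb A}\|^2+\|d_{\mathbb A}\psi\|^2+\|d_A^*\Phi\|^2.\tag{1}$$
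By the Donaldson–Corlette theorem [D1, C], the critical set of $S$ in $\mathcal B$ is therefore homeomorphic to $X$. On $X$ the function $S$ is locally constant and proportional to the volume. We call its finitely many values *levels*. A small neighbourhood of a compact subset of $X$ splits according to level.

### Perturbations

A *Wilson loop* is the trace of the holonomy of the unitary connection $A+\chi\Phi+\psi\alpha$, averaged with a bump form over the parallel circles of an embedded solid torus. Here $\chi$ is a real function and $\alpha$ is a real 1-form on $Y$. A *cylinder function* is a smooth function of finitely many Wilson loops. A *perturbation* is the sum $h$ of a cylinder function and a constant multiple of $\|\Phi\|^2$.

The usual iterated-integral formulas for holonomy [T1; D2, §5.5] give:

**(P1)** For $j\ge3$, the map $\nabla h:H^j\to H^j$ is smooth, with derivatives bounded on bounded sets. The Hessian of $h$ is bounded on $L^2$ and depends continuously on $c\in H^3$.

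**(P2)** Pointwise, $|\nabla h|\le C(1+|\Phi|)$. On a finite cylinder, $\nabla h$ preserves boundedness in $L^6_j$ for each $j\ge1$.

We also need:

**(P3)** Wilson loops separate points and tangent vectors of $\mathcal B$.

To see this, consider based loops decorated with piecewise smooth data $(\chi,\alpha)$. A configuration gives an irreducible $SU(2)$ representation of the free group on these loops. Traces determine this representation, and any first-order deformation of it, up to conjugacy. Undecorated loops then determine $A$ up to gauge. Loops decorated along a short arc determine $\Phi$ and $\psi$. Finally, decorated loops can be approximated by embedded ones.

Choose a countable dense family $\pi_j$ of cylinder functions. As in [KM, §11.6], let $\mathfrak P$ be the Banach space of sums $\sum t_j\pi_j$ with norm $\sum C_j|t_j|$. The weights are so large that (P1) and (P2) hold uniformly on the unit ball.

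An *exhaustion* is a proper function $\varrho:X\to[0,\infty)$ that extends real-analytically to a neighbourhood of $X$ in $\mathcal B$. Write $X_R=\{x\in X:\varrho(x)\le R\}$. Every $Y$ has a semialgebraic exhaustion
$$\varrho=\sum|\sigma_j|^2+\Big(\sum|\sigma_j'-2|^2\Big)^{-1}.$$
Here the $\sigma_j$ are traces generating the character ring, and the $\sigma_j'$ are traces of commutators such that the equations $\sigma'_j=2$ define the reducible locus. Traces extend to $\mathcal B$ by averaging the holonomy of $\mathbb A$ over solid tori.

For any $R_0$, some cylinder function equals $\varrho$ on $X_{R_0}$. Indeed, $X$ lies locally in finite-dimensional submanifolds of $\mathcal B$. By (P3), finitely many Wilson loops give a map that is injective on $X_{R_0}$ and immerses these submanifolds near it. Now use a partition of unity on the target.

If $Y$ is an integral homology sphere, one may instead take $\varrho=h=\|\Phi\|^2$ as in [ME], since this function is proper [T2].

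### Gradings

Let $\delta_c\xi=(d_A\xi,[\Phi,\xi],[\psi,\xi])$ be the infinitesimal gauge action. At a critical point of a perturbation $S'$ of $S$, the extended Hessian is
$$\hat H_c=\begin{pmatrix}\operatorname{Hess}S'&\delta_c\\ \delta_c^*&0\end{pmatrix}.$$
Write its argument $(a,\varphi,\psi',\xi)$ as $u=(a+i\varphi,\psi'+i\xi)$. Put
$$D=\begin{pmatrix}*d&d\\ d^*&0\end{pmatrix},\qquad Lu=i\,\overline{Du},\qquad \tau u=\bar u .$$
Then $\hat H_c-L$ is bounded on $L^2$. For the unperturbed functional and $x\in X$, direct calculation gives
$$\hat H_xu=i\,\overline{\hat D_xu},\qquad \hat D_x=\begin{pmatrix}*d_{\mathbb A}&d_{\bar{\mathbb A}}\\ d_{\mathbb A}^*&0\end{pmatrix}.\tag{2}$$
The operator $\hat D_x$ is $B$-symmetric, and its kernel is $H^1(Y;\operatorname{ad}x)=T_xX$.

For an invertible self-adjoint operator $H=L+\text{bounded}$, let $\operatorname{gr}H$ be the spectral flow from $H$ to any invertible *complex antilinear* operator of the same form. An example is $L+\tau$, whose square is $D^2+1$. The choice does not matter, because antilinear self-adjoint operators have spectrum symmetric about zero. For a nondegenerate critical point put $\operatorname{gr}c=\operatorname{gr}\hat H_c$. This integer is gauge invariant.

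### The main theorem

Write $S_\varepsilon=S+\varepsilon(h+\pi)$ with $\pi\in\mathfrak P$. A *trajectory* is a solution of $\dot c=-\nabla S_\varepsilon$ modulo gauge, continuous in $H^3$. Call $\pi$ *regular on* $\mathcal U\subset\mathcal B$ if the following hold:

- the critical points in $\mathcal U$ are nondegenerate;
- along each trajectory in $\mathcal U$ from $x$ to $x'$, the bounded solutions of the linearised equation on $\mathcal B$ form a space of dimension $\operatorname{gr}x-\operatorname{gr}x'$.

**Theorem 2.1.** *Fix a metric on $Y$, an exhaustion $\varrho$, a number $R_0$, and a perturbation $h$ equal to $\varrho$ on $X_{R_0}$. For all but finitely many $R<R_0$, and every sufficiently small open neighbourhood $\mathcal U$ of $X_R$ in $\mathcal B$, there is $\varepsilon_0>0$ such that the following hold for $0<\varepsilon<\varepsilon_0$ and $\|\pi\|_{\mathfrak P}<\varepsilon_0$.*

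*(a) The critical points of $S_\varepsilon$ in $\mathcal U$ form a compact set. Every trajectory joining two of them at the same level stays in $\mathcal U$.*

*(b) For each $\varepsilon$, a residual set of $\pi$ is regular on $\mathcal U$.*

*(c) Let $\pi$ be regular. For critical points $x,x'\in\mathcal U$ at the same level with $\operatorname{gr}x=\operatorname{gr}x'+1$, there are finitely many trajectories from $x$ to $x'$ up to translation. Let $n(x,x')$ be their count with the signs of §7. Then $dx'=\sum_x n(x,x')\,x$ satisfies $d^2=0$, and the cohomology of this complex is $\mathbb H^*(X_R;P)$ as a graded group.*

*(d) If $\varrho$ is semialgebraic and $R$ is large, this group is $HP^*(Y)$.*

From now on $K=X_{R_0}$. Near $K$ we subtract the level from $S$, so that $S$ vanishes on $X$. "For small $\varepsilon$" means that both $\varepsilon$ and $\|\pi\|_{\mathfrak P}$ are small. Constants $C,\kappa>0$ are independent of both.

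## 3. A finite-dimensional model

Let $\sigma=(\sigma_1,\dots,\sigma_n)$ be averaged traces of the holonomy of $\mathbb A$ that generate the coordinate ring of the character scheme. They are holomorphic, invariant under complex gauge transformations, and satisfy (P1). They identify $X$ with a locally closed subscheme of $\mathbb C^n$. In particular $d\sigma$ is injective on $\ker\hat D_x$. We may append zero components to $\sigma$. Let $\mathrm{Sym}$ be the space of complex symmetric $n\times n$ matrices.

**Lemma 3.1.** *After appending zeros to $\sigma$, there is a real-analytic map $T:\mathbb C^n\to\mathrm{Sym}$ such that, for each $x\in K$, the quadratic form*
$$B(\hat D_xu,u)+2p\cdot d\sigma(u)+p\cdot T(x)p\tag{3}$$
*in $(u,p)$ is nondegenerate.*

*Proof.* The operators $\hat D_x$, $x\in K$, are uniformly bounded perturbations of Hermitian operators. So $\hat D_x+im:H^3\to H^2$ is invertible for a large real $m$.

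Choose local gauges over $K$ and a subordinate partition of unity $\sum\chi_\alpha^2=1$. In each gauge take the first several real orthonormal eigenvectors of $D$, multiplied by $\chi_\alpha$. This gives continuous sections $e_j(x)$ such that $\sum e_jB(e_j,\cdot)$ is as close as we like to the inclusion $H^3\to H^2$ in operator norm. Hence $\hat D_x+im\sum e_jB(e_j,\cdot)$ is invertible. Equivalently,
$$B(\hat D_xu,u)+2\sum r_jB(e_j,u)+\tfrac im\,r\cdot r$$
is nondegenerate in $(u,r)$.

Let $s_l$ be the $B$-gradient of $\sigma_l$. The $s_l$ span the cokernel of $\hat D_x$. So we can write $e_j=\hat D_xb_j+\sum_lM_{jl}s_l$ with $b_j$ and $M$ continuous in $x$. Replacing $u$ by $u-\sum r_jb_j$ turns the form into
$$B(\hat D_xu,u)+2r\cdot M\,d\sigma(u)+r\cdot T'r$$
for a continuous symmetric matrix $T'$. Now consider
$$B(\hat D_xu,u)+2p'\cdot(d\sigma(u)-p'')+2r\cdot Mp''+r\cdot T'r .$$
This is the previous form plus a hyperbolic form in the variables $p''-d\sigma(u)$ and $M^{\top}r-p'$. It is therefore nondegenerate. It has the shape (3), with $p=(p',p'',r)$ and $\sigma$ replaced by $(\sigma,0,0)$. Finally, approximate the resulting continuous $T$ on $K$ by a polynomial in $z,\bar z$. ∎

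For $(z,T)\in\mathbb C^n\times\mathrm{Sym}$, define a function on $\mathcal B\times\mathbb C^n$ by
$$\Lambda_{z,T}(c,p)=S(c)+\operatorname{Im}\big(p\cdot(\sigma(\mathbb A)-z)+\tfrac12p\cdot Tp\big).$$
For $x\in K$, the point $(x,0)$ is critical for $\Lambda_{x,T(x)}$. By (2), its extended Hessian is the imaginary part of (3), so it is nondegenerate.

The implicit function theorem gives a neighbourhood $N$ of $K$ in $\mathbb C^n$, containing no reducible characters, and a real-analytic family $(c_z,p_z)$, $z\in N$, of nondegenerate critical points of $\Lambda_{z,T(z)}$. This family equals $(z,0)$ for $z\in X\cap N$. Let $F(z)$ be the critical value.

**Proposition 3.2.** *After shrinking $N$, we have $\operatorname{Crit}F=X\cap N$, and*
$$R\Gamma_{\{F\ge0\}}(\mathbb Z_N)\big|_{X\cap N}\cong P\otimes\mathfrak o\,[-n]$$
*for a rank one local system $\mathfrak o$.*

We use three known facts.

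**(F1)** [AM; Bu] For a Heegaard splitting $Y=H_0\cup(\Sigma\times[0,1])\cup H_1$, the scheme $X$ is the intersection of the handlebody Lagrangians $L_0,L_1$ in the irreducible character variety of $\Sigma$. Near a point of $X$, choose Darboux coordinates $(a,b)$ with $L_0=\{b=0\}$, $L_1=\{b=dg(a)\}$ and $g(0)=0$. These functions $g$ define a d-critical structure on $X$. The sheaf $P$ is the one attached to this structure and an orientation by [BBDJS, Theorem 6.9].

**(F2)** [J; BBDJS, Theorem 6.9] If a d-critical locus is embedded in a complex manifold $U$ with ideal $\mathcal I$, its d-critical structure is represented by a function modulo $\mathcal I^2$, compatibly with pullback. If $f$ represents it and has Jacobian ideal $\mathcal I$, then the associated sheaf is the perverse sheaf of vanishing cycles $\phi_f(\mathbb Z_U[\dim U])$, twisted by a rank one local system. The sheaf of $X\times\mathbb C^m$ with the pulled-back structure is $\mathrm{pr}^*P[m]$ [BBBJ, §4].

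**(F3)** [KS, Exercise VIII.13] We have $\phi_f\mathbb Z\cong R\Gamma_{\{\operatorname{Re}f\ge0\}}(\mathbb Z)|_{f^{-1}(0)}$. Multiplying $f$ by a nonzero constant does not change the isomorphism class of $\phi_f\mathbb Z$.

*Proof of Proposition 3.2.*

*Step 1: a holomorphic function.* Let $T$ vary independently of $z$, near the graph of $T|_K$. Locally, restrict
$$CS(\mathbb A)+p\cdot(\sigma(\mathbb A)-z)+\tfrac12p\cdot Tp\tag{4}$$
to the complex slice $\mathbb A_x+\ker d_{\mathbb A_x}^*$. Its Hessian is an orthogonal summand of (3). So it has a nondegenerate critical point $(\mathbb A,p)(z,T)$, holomorphic in $(z,T)$.

By gauge invariance, this point is also critical off the slice. The implicit function theorem gives a small complex gauge transformation achieving $d_A^*\Phi=0$. With $\psi=0$ we obtain the critical point of $\Lambda_{z,T}$.

The local critical values, normalised to vanish on $X\times\mathrm{Sym}$, thus have the same imaginary part. They patch to a holomorphic function $f$ near the graph of $T|_K$, with
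$$F(z)=\operatorname{Im}f(z,T(z)),\qquad df=-p\cdot dz+\tfrac12\,p\cdot dT\,p.\tag{5}$$
The Jacobian ideal of $f$ is therefore $(p)$.

*Step 2: $f$ is a critical chart.* Let $\mathcal I$ be the ideal of $X\times\mathrm{Sym}$. Modulo $(p)$, the critical point equations say that $F_{\mathbb A}=0$ and $\sigma(\mathbb A)=z$. The change in holonomy under a homotopy of loops is an integral that is linear in the curvature. So the holonomy of $\mathbb A(z,T)$ is a representation of $\pi_1Y$ over $\mathcal O/(p)$ with traces $z$. Hence $\mathcal I\subset(p)$.

For the converse, use the coordinates of (F1) at $x$. Extend the flat connection $x$ to a holomorphic family $\alpha(a,b)$ of flat connections on $\Sigma$ with the given classes. Extend it likewise to families of flat connections on $H_0$ and $H_1$ with classes $(a,0)$ and $(a,dg(a))$. Such families are obtained by varying the constant transition functions and trivialising with a partition of unity.

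By irreducibility, the families on the collars differ from $\alpha$ by gauge transformations that are holomorphic in $a$ and near the identity. These extend over the handlebodies, so we may assume that the families agree on the collars. Join them over $\Sigma\times[0,1]$ by $\alpha(\gamma_a(t))$, where
$$\gamma_a(t)=(a,\chi(t)\,dg(a))$$
and $\chi$ is a cutoff rising from $0$ to $1$. We obtain connections $\mathbb B_a$ on $Y$ whose curvature $dt\wedge\partial_t\alpha(\gamma_a(t))$ vanishes modulo $(dg)$. The symplectic form $\omega$ is a constant multiple of $\int_\Sigma\operatorname{tr}(\cdot\wedge\cdot)$, so
$$d_aCS(\mathbb B_a)=\text{const}\int_0^1\omega(\partial_a\gamma,\partial_t\gamma)\,dt=k\,dg$$
for a universal constant $k\neq0$.

Extend the inclusion $X\to L_0$ locally to a holomorphic map $a(z)$, and gauge $\mathbb B_{a(z)}$ holomorphically into the slice. Modulo $\mathcal I$ it is flat and has traces $z$. Thus $(\mathbb B_{a(z)},0)$ solves the critical point equations of (4) modulo $\mathcal I$. The gradient of (4) is a local biholomorphism, so
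$$(\mathbb A,p)(z,T)\equiv(\mathbb B_{a(z)},0)\pmod{\mathcal I}.$$
This gives $(p)=\mathcal I$. Taylor expansion of (4) at its critical point gives $f\equiv k\,g(a(z))\pmod{\mathcal I^2}$. By (F2) and (F3),
$$R\Gamma_{\{\operatorname{Im}f\ge0\}}(\mathbb Z)\big|_{X\times\mathrm{Sym}}\cong \mathrm{pr}^*P\otimes\mathfrak o\,[-n]$$
on the domain of $f$.

*Step 3: restriction to the graph.* For $\dot T\in\mathrm{Sym}$, the vector field $\partial_{\dot T}+\frac12(\dot Tp)\cdot\partial_z$ annihilates $f$, by (5). At points of $X\times\mathrm{Sym}$ these fields span a complement to the graph of $T(z)$. Composing their flows gives local product coordinates $(\text{graph})\times\mathrm{Sym}$ in which $f$ does not depend on the second factor. Hence $\operatorname{Crit}F=X\cap N$, and the natural restriction morphism from $R\Gamma_{\{\operatorname{Im}f\ge0\}}(\mathbb Z)$ to $R\Gamma_{\{F\ge0\}}(\mathbb Z)$ is an isomorphism along $X\cap N$. ∎

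Put $\varrho_0(z)=\varrho(c_z)$ and $h_0(z)=h(c_z)$.

**Lemma 3.3.** *There is a finite set $\Delta\subset\mathbb R$ with the following property. Suppose $z_j\to x\in X$ with $\varrho(x)<R_0$. Suppose also that $t_j\,dF(z_j)$ converges to a convex combination of $dh_0(x)$ and $d\varrho_0(x)$, for some $t_j\in\mathbb R$. Then $\varrho(x)\in\Delta$.*

*Proof.* Since $F$ is real-analytic, $X$ has, near $K$, a finite subanalytic stratification satisfying Thom's condition $a_F$ [KP]. This means that every limit of covectors $t_jdF(z_j)$ annihilates the tangent space of the stratum through $x$. On that stratum $h_0=\varrho_0=\varrho$ near $x$. So we may take $\Delta$ to be the set of critical values below $R_0$ of $\varrho$ on the strata. It is bounded, subanalytic and of measure zero, hence finite. ∎

Fix $R<R_0$ outside $\Delta$. Fix $\eta>0$ such that $[R-4\eta,R+4\eta]$ lies below $R_0$ and misses $\Delta$.

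## 4. Galerkin approximation

Let $\mathcal L$ be a self-adjoint operator with compact inverse on a Hilbert space $E$. Let $Q_\lambda$ be its spectral projection for $[-\lambda,\lambda]$. Let $\mathcal N\subset E$ be closed and bounded.

A field $V=\mathcal L+b$ is *semilinear* if $b$ is a smooth $E$-valued map near $\mathcal N$, with $b$ and $db$ bounded on $\mathcal N$. Trajectories of $V$ are solutions of $\dot u=-V(u)$. We say that $\mathcal N$ *isolates* $V$ if every complete trajectory in $\mathcal N$ lies in its interior.

Let $G=(\partial_t+\mathcal L)^{-1}$, acting on bounded continuous paths with the supremum norm. Complete trajectories of $V$, and of $Q_\lambda V$ on $Q_\lambda E$, are respectively the zeros of
$$\Theta(u)=u+G\,b(u),\qquad \Theta_\lambda(u)=u+Q_\lambda G\,b(u).$$
The explicit exponential kernel of $G$ gives
$$\|(1-Q_\lambda)G\|_{\mathrm{op}}\le2/\lambda.\tag{6}$$
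By (6) and Arzelà–Ascoli, $G$ takes bounded sets to sets that are precompact for locally uniform convergence. So sequences of complete trajectories in $\mathcal N$ have locally uniformly convergent subsequences. This remains true if $b$ varies in a convergent sequence or if $\lambda\to\infty$.

In particular, if $\mathcal N$ isolates a path $V_s$ of semilinear fields, then $\mathcal N\cap Q_\lambda E$ isolates every $Q_\lambda V_s$ for large $\lambda$. Their Conley indices agree.

**Proposition 4.1.** *Suppose $\mathcal N$ isolates $V$, and assume:*

1. *$V$ has finitely many zeros in $\mathcal N$, and each complete trajectory in $\mathcal N$ converges to zeros at both ends;*
2. *at each zero, $dV(x)$ has no imaginary eigenvalue, and for large $\lambda$ its truncation has unstable dimension $\operatorname{gr}x+m_\lambda$, with $m_\lambda$ independent of $x$;*
3. *along each trajectory from $x$ to $x'$, the bounded solutions of the linearised equation have dimension $\operatorname{gr}x-\operatorname{gr}x'$.*

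*Then there are finitely many trajectories with grading difference one, up to translation. For large $\lambda$ they correspond bijectively to those of $Q_\lambda V$. With the resulting signs they define a complex computing the cohomology of the Conley index of $Q_\lambda V$, shifted down by $m_\lambda$. This also holds with coefficients in a rank one local system.*

*Proof.* Let $x$ be a zero. A bounded solution of $\dot u=-dV(x)u$ has Fourier transform supported in the imaginary spectrum, so it vanishes. By translation and compactness, $d\Theta_x$ is bounded below. By (6), so is $d\Theta_\lambda$ at $x$, uniformly for large $\lambda$. The truncated linear equation is then hyperbolic, so $d\Theta_\lambda$ is invertible, and hence so is $d\Theta_x$.

By the inverse function theorem, there is a fixed ball about $x$ containing exactly one complete trajectory of $Q_\lambda V$. By translation invariance this is a zero $x_\lambda$. It is hyperbolic, has unstable dimension $\operatorname{gr}x+m_\lambda$, and tends to $x$.

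Let $v$ be a trajectory from $x$ to $x'$, and work in $C([-\infty,\infty];E)$. Patching the inverses at the two ends gives an inverse of $d\Theta_v$ modulo compact operators. By (6), its index is that of $d\Theta_\lambda$ at $v$. The latter operator is block triangular, with the identity on the high modes and an ordinary differential operator on the low modes. So the index is $\operatorname{gr}x-\operatorname{gr}x'$. By assumption 3, $d\Theta_v$ is onto.

Because of translations, a nonconstant $v$ has index at least one. If the index is one, the zeros of $\Theta_\lambda$ in a fixed neighbourhood of $v$ form an arc. This arc consists of translates of a single transverse trajectory $v_\lambda$, and $v_\lambda\to v$ uniformly.

It remains to exclude other trajectories. Let $u_j$ be nonconstant complete trajectories of $Q_{\lambda_j}V$ in $\mathcal N$, with $\lambda_j\to\infty$. We allow $\lambda_j=\infty$. Let $O$ be a union of small disjoint balls about the zeros. After translating and passing to a subsequence, $u_j$ converges locally to a nonconstant trajectory $v$.

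Suppose that $u_j$ later leaves the ball about the endpoint of $v$. Translating by the first exit time gives a further nonconstant limit, which starts at that endpoint. The same applies backwards in time. Each new piece lowers the grading, so the process stops. Thus, for large $j$, $u_j$ joins two zeros whose grading difference is at least the number of pieces. If the difference is one, there is one piece however small $O$ is. Then $u_j\to v$ uniformly, and $u_j$ is a translate of $v_{\lambda_j}$.

This proves finiteness and the bijection. It also shows that, for large $\lambda$, the isolated invariant set consists of hyperbolic zeros and connecting orbits that strictly lower the index, and that the orbits lowering it by one are transverse. For such a set, the orbit-counting complex computes the cohomology of the Conley index [F; Sa]. Indeed, it is the cellular complex of the filtration by index, so local coefficients are allowed. ∎

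## 5. Global coordinates for the flow

We now add variables so that the Kapustin–Witten flow near $K$ becomes semilinear on a fixed Hilbert space.

By elliptic regularity and the implicit function theorem in each $H^j$, the family $c_z$ is smooth on $N\times Y$ in suitable local gauges. Its stabilisers are $\pm1$, so it defines an $SO(3)$ bundle $\mathrm{ad}\to N\times Y$. Embed this bundle isometrically in a trivial bundle $\mathbb R^m$. Put
$$E'=H^3\big(Y;(\Lambda^1\oplus\Lambda^0)\otimes\mathbb C^m\big)\oplus\mathbb C^n,\qquad E=\mathbb C^n\oplus E'.$$
Let $\mathcal L=L+\tau$, with $L=0$ on the finite-dimensional summands. Give $E$ the norm $\|\mathcal L^3\cdot\|$. The projections $Q_\lambda$ are complex linear.

Let $\mathcal K_z$ be the Coulomb slice at $c_z$. It consists of the $\mathrm{ad}$-valued sections with $\xi=0$ and $\delta_{c_z}^*(a,\varphi,\psi')=0$. Let $\Pi_z$ be the $L^2$ projection onto it.

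The complement $\mathcal K_z^\perp$ is the sum of $\operatorname{im}\delta_{c_z}$, the $\mathrm{ad}$-valued $\xi$ component, and the $\mathrm{ad}^\perp$-valued sections. It carries the invertible self-adjoint operator
$$M_z=\begin{pmatrix}0&\delta_{c_z}\\ \delta_{c_z}^*&0\end{pmatrix}\oplus(L^\perp+\tau),$$
where $L^\perp$ is $L$ coupled to the projected connection on $\mathrm{ad}^\perp$.

The projection $\Pi_z$ is pseudodifferential of order zero. Its symbol projects onto the $\mathrm{ad}$-valued vectors with $\xi=0$ and $a$ orthogonal to the covector. This commutes with the symbol of $L$. On the complement, $L$ and $M_z$ have the same symbol. Therefore
$$[L,\Pi_z]\quad\text{and}\quad(M_z-L)(1-\Pi_z)\quad\text{have order zero, smoothly in }z.\tag{7}$$

For $z\in N$, write $u\in E'$ as $(v+w,\ p-p_z)$ with $v\in\mathcal K_z$ and $w\in\mathcal K_z^\perp$. Set
$$c=c_z+v,\qquad q=\sigma(\mathbb A)-z+\tfrac12T(z)p,$$
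$$\Psi_\varepsilon(z,u)=S_\varepsilon(c)+\operatorname{Im}(p\cdot q)+\tfrac12\langle M_zw,w\rangle=\Psi+\varepsilon\hat h,$$
where $\hat h=(h+\pi)(c)$. We work on
$$\mathcal N=N'\times\{\|u\|_{E'}\le r'\},$$
with $r'$ small and $N'$ a small compact neighbourhood of $X_R$ in $N$. We require that $X\cap N'\subset X_{R+\eta}$, that every component of $N'$ meet $X$, and that $\mathfrak o$ extend over $N'$. By the slice theorem, $([c],p,z,w)$ are also coordinates on $\mathcal N$.

By (7) and (P1), $\nabla\Psi_\varepsilon$ is semilinear. Its derivative is $\mathcal L$ plus an $L^2$-bounded operator that depends continuously on the point. By construction, $u=0$ is a nondegenerate critical point of $\Psi(z,\cdot)$ with value $F(z)$. Let $H_z$ be its Hessian. For $z\in X$, the operator $H_z$ is antilinear by (2).

The implicit function theorem gives a nearby critical point $u_\varepsilon(z)$ of $\Psi_\varepsilon(z,\cdot)$, of size $O(\varepsilon)$ in $C^1(N';H^4)$. Its value is
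$$F_\varepsilon=F+\varepsilon h_0+o(\varepsilon)\quad\text{in }C^1(N').\tag{8}$$
Put $u'=u-u_\varepsilon(z)$. Integrating the Hessian along the segment from $u_\varepsilon(z)$ to $u$ gives
$$\big\|\nabla\Psi_\varepsilon(z,u)-(\nabla F_\varepsilon(z),H_zu')\big\|\le\tfrac1{10}\|H_zu'\|\tag{9}$$
for small $r'$ and $\varepsilon$. Also $|\Psi|\le|F(z)|+C\|H_zu\|^2$. The classical Łojasiewicz inequality for $F$ therefore gives $\theta\in[\frac12,1)$ such that
$$|\nabla F|\ge\kappa|F|^\theta\ \text{ on }N',\qquad \|\nabla\Psi\|\ge\kappa|\Psi|^\theta\ \text{ on }\mathcal N.\tag{10}$$

We define two vector fields by their flows.

- **The field $V_0$.** The class $[c]$ follows $-\nabla S_\varepsilon$. The pair $(p,q)$ follows the downward Euclidean gradient of $\operatorname{Im}(p\cdot q)$. Finally, $(1-\Pi_z)\dot w=-M_zw$.
- **The field $V_1$.** Here $\dot z=-\nabla F_\varepsilon(z)$ and $\dot u'=-H_zu'$.

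The first rule determines $\dot z$, because $\partial q/\partial z=-1+O(|p|)$. For both fields, $|\dot z|$ is as small as we like once $\mathcal N$ and $\varepsilon$ are small.

**Lemma 5.1.** *Both fields are semilinear. For small $\varepsilon\ge0$, each $V_s=(1-s)V_0+sV_1$ satisfies*
$$d\Psi_\varepsilon(V_s)\ge\kappa\big(\|\nabla\Psi_\varepsilon\|^2+|d\hat h(V_s)|^2\big).\tag{11}$$
*Complete trajectories of $V_0$ in $\mathcal N$ have $p=q=w=0$, and so do bounded solutions of the linearised equations along them. Complete trajectories of $V_1$ in $\mathcal N$ have $u'=0$.*

*Proof.* The field $V_1$ is semilinear by inspection. For $V_0$, the velocity $\dot z$ is a smooth function on $\mathcal N$. In a local gauge,
$$\dot v=-\nabla S_\varepsilon(c)-\dot c_z+\delta_c\zeta,$$
where $\zeta$ is determined by differentiating $\delta_{c_z}^*v=0$. Gauge invariance gives $\delta_c^*\nabla S_\varepsilon(c)=0$, so
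$$\delta_{c_z}^*\delta_c\zeta=(\delta_{c_z}^*-\delta_c^*)\nabla S_\varepsilon(c)+\delta_{c_z}^*\dot c_z-\dot\delta_{c_z}^*v.$$
The right side is a smooth $H^2$-valued function on $\mathcal N$. Hence $\delta_c\zeta$ is a smooth $H^3$-valued function. Together with (7), this shows that $V_0$ is semilinear.

Put $\nu^2=\|\nabla S_\varepsilon\|^2+|p|^2+|q|^2+\|M_zw\|^2$. Then
$$d\Psi_\varepsilon(V_0)=\nu^2+O(|\dot z|\,\|w\|^2)\ge\tfrac12\nu^2.$$
The chain rule bounds $\|\nabla\Psi_\varepsilon\|$ and $|d\hat h(V_0)|$ by $C\nu$. This proves (11) for $V_0$. For $V_1$ it follows from (9) and $du_\varepsilon=O(\varepsilon)$. The inequality is convex in the field, so it holds for all $V_s$.

For the last statements, consider $\dot y=-H_{z(t)}y+\Gamma(t)y$, where $|\dot z|$ and the $L^2$ operator norm of $\Gamma$ are small. Then
$$\tfrac d{dt}\langle H_zy,y\rangle\le-\|H_zy\|^2.\tag{12}$$
For a bounded solution, $\|H_zy\|^2$ is integrable. So the monotone quantity $\langle H_zy,y\rangle$ tends to zero at both ends, and $y=0$. This applies to $w$ and to $u'$. The system for $(p,q)$ is linear and hyperbolic. ∎

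Thus complete trajectories of $V_0$ in $\mathcal N$ are Kapustin–Witten trajectories, lifted by $z=\sigma(\mathbb A)$ and $p=w=0$. We take $\mathcal U$ so small that its closure, in the space of all gauge classes, lies in $\mathcal B$ and lifts into the interior of $\mathcal N$.

**Lemma 5.2.** *At the lift of a nondegenerate critical point $c$ of $S_\varepsilon$, the field $V_0$ satisfies assumption 2 of Proposition 4.1, with the grading of §2 and $m_\lambda=\dim_{\mathbb C}Q_\lambda E$.*

*Proof.* Let $\mathcal H$ be the Hessian of $\Psi_\varepsilon$ at this point. It is obtained from
$$\operatorname{Hess}S_\varepsilon|_{\mathcal K_z}\ \oplus\ M_z\ \oplus\ \operatorname{Hess}\operatorname{Im}(p\cdot q)$$
by triangular substitutions that differ from the identity by finite rank and can be deformed to it. Now move the centre of the slice from $c_z$ to $c$ along a segment. The slices remain transverse to the gauge orbit of $c$. This joins $\mathcal H$, through invertible operators, to the sum of $\hat H_c$ and an invertible antilinear operator. Hence $\operatorname{gr}\mathcal H=\operatorname{gr}c$.

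Write $\mathcal H=\mathcal L+b$. Since $(b-Q_\lambda bQ_\lambda)\mathcal L^{-1}\to0$ in norm, the spectral flow from $\mathcal H$ to $\mathcal L$ can be computed on $Q_\lambda E$. So $Q_\lambda\mathcal HQ_\lambda$ has Morse index $\operatorname{gr}c+m_\lambda$.

Linearising (11) gives $\langle\mathcal Hy,dV_0\,y\rangle\ge\kappa\|\mathcal Hy\|^2$. The same kind of inequality holds on the segment from $dV_0$ to $\mathcal H$. It excludes nonzero periodic solutions, and hence imaginary eigenvalues. As in the proof of Proposition 4.1, the truncations along this segment are hyperbolic for large $\lambda$. So they all have the same unstable dimension. ∎

## 6. Compactness

The first lemma prevents trajectories from drifting to infinity along $X$.

**Lemma 6.1.** *For small $\varepsilon>0$:*

*(i) every critical point of $\Psi_\varepsilon$ in $\mathcal N$ has $|\Psi|<\eta\varepsilon$ and $\hat h<R-3\eta$;*

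*(ii) if a trajectory $(-\infty,t_0]\to\mathcal N$ of some $V_s$ has a critical point in its backward limit set, then along it*
$$\hat h\le R-\eta+C|\Psi|^{1-\theta}.$$

*Proof.* At a critical point, $\|\nabla\Psi\|\le C\varepsilon$. So $|\Psi|=o(\varepsilon)$ by (10). By (9), $u=u_\varepsilon(z)$ and $dF_\varepsilon(z)=0$. By (8) and Lemma 3.3, any limit of such points as $(\varepsilon,\pi)\to0$ lies in $X\cap N'$ and has $\varrho\in\Delta$. It therefore has $\varrho<R-4\eta$. This proves (i).

In (ii), monotonicity gives $\Psi+\varepsilon\hat h\le\varepsilon(R-2\eta)$. So $\hat h\le R-\eta$ wherever $\Psi\ge-\eta\varepsilon$.

Where $\Psi\le-\eta\varepsilon$, we have $|\Psi|^\theta\gg\varepsilon$. Then (10) gives $\|\nabla\Psi_\varepsilon\|\ge\frac\kappa2|\Psi|^\theta$. By (11),
$$d\Psi_\varepsilon(V_s)\ge\kappa^2|\Psi|^\theta\,|d\hat h(V_s)|.$$
Subtracting $\varepsilon\,d\hat h(V_s)$ gives $d\Psi(V_s)\ge\frac12\kappa^2|\Psi|^\theta|d\hat h(V_s)|$. So $\hat h-C|\Psi|^{1-\theta}$ is nonincreasing in this region, for a suitable $C$. By (i), the trajectory can only enter the region through $\Psi=-\eta\varepsilon$, where $\hat h\le R-\eta$. ∎

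**Corollary 6.2.** *Given any neighbourhood of $X_{R-\eta}\times\{0\}$, for small $\varepsilon>0$ it contains every complete trajectory in $\mathcal N$ of every $V_s$. In particular $\mathcal N$ isolates all $V_s$.*

*Proof.* Complete trajectories have precompact image, and by (11) their limit sets are critical. Take a sequence of them with $(\varepsilon,\pi)\to0$, arbitrarily translated. A subsequence converges to a complete trajectory for $\varepsilon=0$. Since $\Psi$ vanishes on its critical set, (11) forces this limit to lie in $X\times\{0\}$. By Lemma 6.1(ii), it lies in $X_{R-\eta}\times\{0\}$. ∎

Next we treat solutions that are not assumed to lie in $\mathcal N$.

**Lemma 6.3.** *Let $c_j$ solve the perturbed equations on $Z=[-1,1]\times Y$ in temporal gauge, with $(\varepsilon_j,\pi_j)\to0$ and $\|\dot c_j\|_{L^2(Z)}\to0$. Suppose $\|\Phi_j(0)\|+\|\psi_j(0)\|$ is bounded. Then a subsequence of $c_j(0)$ converges in $H^3$, modulo gauge, to a possibly reducible critical point of $S$.*

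*Proof.* We drop the index $j$. The norms $\|\phi(t)\|$ are uniformly bounded. By (P2) and (1), the quantities $F_{\mathbb A}$, $d_A^*\Phi$ and $d_A\psi$ tend to zero in $L^2(Z)$. On each slice we have the Weitzenböck identity
$$|F_{\mathbb A}|^2+|d_A^*\Phi|^2=|F_A|^2+|\nabla_A\Phi|^2+|\Phi\wedge\Phi|^2+\operatorname{Ric}(\Phi,\Phi)+\operatorname{div}\Xi,$$
with $|\Xi|\le C|\Phi||\nabla_A\Phi|$. For a fixed smooth function $\chi$ on $Z$, multiply by $\chi^2$ and integrate. This gives
$$\int_Z\chi^2\big(|F_{\mathbf A}|^2+|\nabla_{\mathbf A}\phi|^2\big)\le o(1)+C\int_Z(\chi^2+|d\chi|^2)|\phi|^2.$$
Taking $\chi=1$ and using the Kato and Sobolev inequalities bounds $\phi$ in $L^4(Z)$. For general $\chi$, the Hölder and Sobolev inequalities then give
$$\|\chi F_{\mathbf A}\|_{L^2}^2+\|\chi\phi\|_{L^4}^2\le o(1)+C\|\chi\|_{L^4_1}^2.$$

In dimension four there are logarithmic cutoffs equal to $1$ near a given point and arbitrarily small in $L^4_1$. So each interior point has a ball on which $\|F_{\mathbf A}\|_{L^2}+\|\phi\|_{L^4}$ is as small as we like for large $j$.

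In Uhlenbeck's Coulomb gauge [U] on this ball, $U=(\mathbf A,\phi)$ is small in $L^4$. It satisfies a first-order elliptic system
$$\mathcal DU=U\#U+O(1+|U|),$$
where $\#$ is bilinear. Since $L^3_1\subset L^{12}$, the quadratic term can be absorbed in the interior $L^3_1$ estimate. The right side is then bounded in $L^6$, which gives an interior $L^6_1$ bound.

The local gauges patch to give an $L^6_1$ bound on a smaller cylinder [U]. By (P2), the perturbation term is then bounded in $L^6_1$. Repeating the elliptic estimate and the patching gives interior $L^6_l$ bounds for every $l$. The lemma follows. ∎

**Proof of Theorem 2.1(a).** By Corollary 6.2, for small $\varepsilon$ every complete trajectory of $V_0$ in $\mathcal N$ projects into $\mathcal U$. So the critical points in $\mathcal U$ are the zeros of $V_0$ in $\mathcal N$, and they form a compact set by §4.

By Lemma 6.1(i), a trajectory joining two of them at the same level has energy $\int\|\dot c\|^2=O(\varepsilon)$. Suppose such trajectories leave $\mathcal U$ along a sequence $(\varepsilon,\pi)\to0$. Translate so that the first exit is at time $0$. By Lemma 6.3, the exit points subconverge to a point $x\in X\cap\partial\mathcal U$. Lemma 6.1(ii) applies on $(-\infty,0]$ and gives $\varrho(x)\le R-\eta$. So $x\in\mathcal U$, a contradiction. ∎

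**Proof of Theorem 2.1(b).** We verify the hypothesis of the usual Sard–Smale argument [D2, §5.5]. By (P3), gradients of cylinder functions span a dense subspace of each tangent space. So the critical points are nondegenerate for an open dense set of $\pi$. The linearisation along a trajectory is then Fredholm with index the grading difference, by §4 and Lemma 5.2.

Let $\zeta\ne0$ be in its cokernel at a nonconstant trajectory. Then $\zeta$ is a decaying solution of the adjoint equation. It is nowhere zero, by unique continuation for bounded perturbations of $\partial_t-\mathcal L$ [KM, §7.1]. The pairing $\langle\zeta,\dot c\rangle$ is constant, hence zero.

Choose $t_0$ with $\dot c(t_0)\neq0$. Since $S_\varepsilon$ strictly decreases at $t_0$, the point $c(t_0)$ occurs only once in the compact closure of the trajectory. By (P3), there is a finite set of Wilson loops $W$ such that $W(c(t_0))$ also occurs only once, and such that $dW(\dot c)$ and $dW(\zeta)$ are independent at $t_0$. A suitable $g$ supported near $W(c(t_0))$ then has
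$$\int\langle\nabla(g\circ W),\zeta\rangle\,dt\ne0.$$
By density, the same holds for some element of $\mathfrak P$. So the universal linearisation is onto, and Sard–Smale applies. ∎

## 7. Computing the cohomology

**Lemma 7.1.** *For small $\varepsilon>0$, the maximal invariant set of $-\nabla F_\varepsilon$ in $N'$ has an index pair $(J,J_-)$, after modifying the field away from that set, such that*
$$H^*(J,J_-;\mathfrak l)\cong\mathbb H^{*-n}(X_R;P\otimes\mathfrak o\otimes\mathfrak l)$$
*for every rank one local system $\mathfrak l$ on $N'$.*

*Proof.* *Step 1: a neighbourhood of $X_R$.* The function
$$\beta=|\nabla F|^2+\max(\varrho_0-R,0)^2$$
is $C^1$ and subanalytic. Its zero set in $N'$ is $X_R$. Put $N_r=\{z\in N':\beta\le r\}$. By Hardt's triviality theorem, the groups $H^*(N_r,N_r\cap\{F<0\};\mathfrak l)$ stabilise as $r\to0$. By Proposition 3.2, for small $r$,
$$H^*(N_r,N_r\cap\{F<0\};\mathfrak l)\cong\mathbb H^{*-n}(X_R;P\otimes\mathfrak o\otimes\mathfrak l).\tag{13}$$

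For small $r$, no point of $N_r\setminus X$ with $F\ge0$ satisfies $(1-s)dF+s\,d\beta=0$ with $s\in[0,1]$. Otherwise curve selection gives an analytic arc of such points issuing from $X_R$. Near its start, $\beta'>0$ and $F'\ge0$. This forces $s=0$ and $dF=0$, which is impossible off $X$.

Fix such an $r$, also requiring that $\sqrt r<\eta$, that $N_r\subset\operatorname{int}N'$, and that $|h_0-\varrho_0|<\eta$ on $N_r$.

*Step 2: the boundary.* We claim that for small $\delta$ and $\varepsilon$, at points where $\beta=r$ and $F\ge-\delta$,
$$a\,dF+b\,dF_\varepsilon+e\,d\beta=0\ \text{ with }a,b,e\ge0\quad\Longrightarrow\quad b=e=0.\tag{14}$$
Otherwise take counterexamples with $\delta,\varepsilon,\pi\to0$, converging to a point $z$ with $F(z)\ge0$.

If $z\notin X$, normalising $a+b+e=1$ contradicts Step 1. If $z\in X$, then $\varrho(z)=R+\sqrt r$ and $d\beta(z)=2\sqrt r\,d\varrho_0(z)$. Divide the relation by $b\varepsilon+2e\sqrt r$ and use (8). We find that multiples of $dF$ converge to a convex combination of $dh_0(z)$ and $d\varrho_0(z)$. This contradicts Lemma 3.3, and proves (14).

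Fix $\delta$ and put
$$J=N_r\cap\{F\ge-\delta\},\qquad J_-=N_r\cap\{F=-\delta\}.$$
By (14), $J\cap\{F<0\}$ carries a vector field that decreases $F$ at unit speed and points inward along $\beta=r$. Its flow retracts this set onto $J_-$. By excision, $H^*(J,J_-;\mathfrak l)$ is the group (13).

*Step 3: the flow.* Assume $\eta\varepsilon<\delta$. By (10), $dF(\nabla F_\varepsilon)>0$ where $F\le-\eta\varepsilon$. Covectors with no nontrivial nonnegative relation are all positive on some vector. So (14) and a partition of unity give a field $V'$ on $J$, equal to $\nabla F_\varepsilon$ on $\{\beta\le r/2\}$, such that:

- $d\beta(V')>0$ where $\beta=r$;
- $dF(V')>0$ where $F\le-\eta\varepsilon$;
- $dF_\varepsilon(V')>0$ away from $\operatorname{Crit}F_\varepsilon$.

Then $(J,J_-)$ is an index pair for $-V'$. We must check that the invariant set has not changed.

A complete trajectory of $-V'$ in $J$ has its limit sets in $\operatorname{Crit}F_\varepsilon$. There, $|\nabla F|=O(\varepsilon)$, $F=o(\varepsilon)$ and $h_0<R-3\eta$, as in Lemma 6.1. The trajectory cannot leave $\{F\le-\eta\varepsilon\}$ in forward time, so it never enters this set. Monotonicity of $F_\varepsilon$ then gives $h_0\le R-2\eta+o(1)$. Hence $\varrho_0<R$ and $\beta=|\nabla F|^2$ along the trajectory.

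Passing from $\beta=r/4$ to $\beta=r/2$ would lower $F_\varepsilon$ by an amount bounded below independently of $\varepsilon$. The total drop is $O(\varepsilon)$. So the trajectory stays in $\{\beta<r/2\}$, where the field is unmodified. Conversely, Corollary 6.2 for $V_1$ shows that every complete trajectory of $-\nabla F_\varepsilon$ in $N'$ lies in $J\cap\{\beta<r/2\}$. ∎

**Proof of Theorem 2.1(c).** By part (a) and Corollary 6.2, the trajectories to be counted are exactly the complete trajectories of $V_0$ in $\mathcal N$. They converge at both ends, because the critical set is finite. By Lemmas 5.1 and 5.2 and regularity, Proposition 4.1 applies. So the counts are finite and $d^2=0$. The complex computes the cohomology of the Conley index of $Q_\lambda V_0$, shifted down by $m_\lambda$.

By Corollary 6.2, we may replace $V_0$ by $V_1$. Next replace $u_\varepsilon$ by $su_\varepsilon$ in the definition of $V_1$, and let $s$ decrease to $0$. By (12), complete trajectories satisfy $u=su_\varepsilon(z)$, so isolation persists. We arrive at the finite-dimensional flow
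$$\dot z=-\mu\,\nabla F_\varepsilon(z),\qquad\dot u=-Q_\lambda H_zQ_\lambda u,\tag{15}$$
with $\mu=1$.

For large $\lambda$, the operators $Q_\lambda H_zQ_\lambda$ are uniformly invertible on $Q_\lambda E'$, and (12) holds for them too. So we may decrease $\mu$ to any positive value without losing isolation.

Let $E^\pm\to N'$ be their positive and negative eigenbundles. Since $H_z$ is antilinear on $X$,
$$\operatorname{rank}E^-=\dim_{\mathbb C}Q_\lambda E'=m_\lambda-n.$$
Modify the base field as in Lemma 7.1. For small $\mu$, the flow (15) enters the disc bundle of $E^+$ and exits that of $E^-$. The product of these disc bundles over $J$ therefore gives an index pair. So the Conley index is the Thom space of $E^-$ over $(J,J_-)$.

Give each Kapustin–Witten trajectory the sign of its Galerkin approximation, with coefficients in the local system $\mathfrak o\otimes\operatorname{or}(E^-)$. By the Thom isomorphism and Lemma 7.1, the degree $j$ cohomology of the complex is
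$$H^{\,j+m_\lambda-\operatorname{rank}E^-}(J,J_-;\mathfrak o)=H^{j+n}(J,J_-;\mathfrak o)\cong\mathbb H^j(X_R;P).\qquad∎$$

**Proof of Theorem 2.1(d).** The Lagrangians $L_0,L_1$ are algebraic, so $P$ is constructible for an algebraic stratification of $X$ [AM; BBDJS, §6]. By Hardt's theorem, a proper semialgebraic $\varrho$ is a trivial stratified fibration over some interval $[R_1,\infty)$. Hence $\mathbb H^*(X;P)\cong\mathbb H^*(X_R;P)$ for $R>R_1$. ∎

This proves Theorem A.

## 8. Proof of Theorem B

The plane curve $(y^2-x^3)^2-4x^5y-x^7=0$ is parametrised by $(t^4,t^6+t^7)$. Its Milnor number is $16$, and its knot is the $(2,13)$ cable of the trefoil. So the surface singularity has $\mu=4\cdot16=64$.

Its link $Y$ is the fivefold cyclic branched cover of this knot. By [NW], $Y$ is the splice of $\Sigma_1=\Sigma(2,3,5)$ and $\Sigma_2=\Sigma(2,5,13)$, along the fibres of orders $5$ and $13$ respectively. Write $Y=M_1\cup_{T}M_2$, and let $\ell_i$ be the longitude of $M_i$. Then $M_1$ is the trefoil complement, and $\pi_1M_2=\langle a,b\mid a^2=b^5\rangle$. The roots of their Alexander polynomials are the primitive sixth and tenth roots of unity respectively.

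The invariant $\lambda^P(Y)$ is the Euler characteristic of $X$ weighted by the Behrend function [Be; Bu]. This function depends only on the analytic germ of the scheme. It equals $1$ at a reduced isolated point. We divide the irreducible representations $\rho$ into three classes.

*Reducible on $M_2$.* The longitude $\ell_2$ lies in the second commutator subgroup, so $\rho(\ell_2)=1$. Thus $\rho|_{M_1}$ factors through the perfect group $\pi_1\Sigma_1$, and is either trivial or irreducible. If it were trivial, $\rho$ would be reducible. So it is irreducible, and $\rho(\ell_1)^5$ is central.

No fifth root of unity is a root of the Alexander polynomial of $M_2$. Hence $\rho|_{M_2}$ is abelian, and every $\operatorname{ad}\rho$ cocycle on $\pi_1M_2$ factors through the abelianisation. So $\rho$ and its cocycles are pulled back by the surjection $\pi_1Y\to\pi_1\Sigma_1$.

By [BC], $\Sigma(p,q,r)$ has $(p-1)(q-1)(r-1)/4$ irreducible characters, all with $H^1=0$. This class therefore consists of $2$ reduced isolated points.

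*Reducible on $M_1$.* The same argument, with thirteenth roots of unity, gives $1\cdot4\cdot12/4=12$ reduced isolated points.

*Irreducible on both pieces.* Both Seifert fibres have central image. They span a subgroup of $\pi_1T$ of index $5\cdot13-6\cdot10=5$, so $\rho(\pi_1T)$ is finite. It is not central, since $\pi_1T$ normally generates $\pi_1M_1$. Its centraliser is therefore a maximal torus. So the nonempty fibres of the restriction map to the character varieties of the two pieces are copies of $\mathbb C^*$.

Choose $\gamma\in\pi_1T$ with $\rho(\gamma)$ noncentral, and let $\rho(\gamma)_0$ be its trace-free part. Conjugating $\rho|_{M_2}$ by $\exp(s\,\rho(\gamma)_0)$ defines a holomorphic flow on the scheme $X$. This flow is transitive on the fibre through $\rho$. So the Behrend function is constant on each fibre. Since $\chi(\mathbb C^*)=0$, this class contributes zero.

Therefore $\lambda^P(Y)=2+12=14$, whereas $\mu/4=16$. ∎
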